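\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Gam}{\Gamma}
\newcommand{\n}{\mathcal N}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\bg}{\mathbf g}
\newcommand{\bw}{\mathbf w}
\newcommand{\m}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\Div}{\operatorname{div}}

\title[Global uniqueness of transonic shocks]{Global uniqueness of 3-D axisymmetric transonic shock solutions of the full Euler system in slender divergent nozzles}
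\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the exit pressure uniquely determines a transonic shock solution of the 3-D steady full Euler system in every sufficiently slender axisymmetric divergent nozzle. Uniqueness holds among all axisymmetric piecewise $C^1$ solutions whose downstream part is subsonic and has positive axial velocity. We assume no closeness to a background solution, no bound on derivatives, and no uniform distance from sonic or stagnation states. The profile and the area ratio of the nozzle and the strength of the shock are arbitrary. The proof combines relative forms of the two momentum equations with a study of the level curves of the pressure.
\end{abstract}

\maketitle

\section{Introduction}

Courant and Friedrichs \cite[\S147]{CF} explain the working of a de Laval nozzle by the quasi-one-dimensional approximation, which is designed for slender nozzles. The gas reaches the sound speed at the throat and keeps accelerating behind it. When the exit pressure lies in a certain interval, a shock stands in the divergent part and returns the gas to subsonic speed, and the exit pressure selects exactly one position for this shock. For the equations of gas dynamics themselves, they single out the question of when the boundary conditions determine a steady flow with shocks uniquely \cite[p.~372]{CF}.

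Most of the rigorous theory is perturbative. Flat and almost flat nozzles were treated in \cite{ChF,Ch,FX,FG}, among many other papers. In divergent nozzles, the stability of radial transonic shocks was proved by Bae and Feldman \cite{BF} for a non-isentropic potential model, and by Li, Xin and Yin \cite{LXY13} for the 2-D Euler system. Axisymmetric perturbations in three dimensions were treated by Li, Xin and Yin \cite{LXY10}, Park \cite{P}, and Weng, Xie and Xin \cite{WXX}. For perturbations without symmetry, see \cite{LXY11,LiuXY,WX,W}. Uniqueness in these works means uniqueness among solutions close to the background solution in a H\"older norm.

Much less is known about uniqueness in the large. For potential flow it follows from comparison principles in straight ducts \cite{CY}, in conical nozzles \cite{LY} and in approximate nozzles \cite{HLY}. That model ignores the entropy and the vorticity produced by a curved shock. For the full Euler system, Fang, Liu and Yuan \cite{FLY} proved that the normal shock in a 2-D straight duct is unique up to translation among all piecewise $C^1$ transonic shock solutions with positive axial velocity. Fang, Gao and Xiang \cite{FGX} obtained uniqueness in 2-D expanding nozzles that are small perturbations of a straight duct, under an additional condition on the pressure across the shock. These two papers are the closest to ours. We know of no such theorem for the full Euler system in three dimensions, or in a nozzle whose area changes by a definite amount.

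In this paper we prove one (Theorem \ref{mainthm}). The nozzle has radius $h(\eps x)$, where $h$ is any increasing profile and $\eps$ is small. The incoming supersonic flow is given and has no swirl. For each exit pressure inside the interval of Courant and Friedrichs, there is exactly one axisymmetric transonic shock solution with positive axial velocity. For exit pressures away from this interval there is none. Only the data are slowly varying. A competing solution may have a strongly curved shock and arbitrarily large vorticity, and it may come arbitrarily close to sonic speed, to stagnation and to backflow. The result also applies to de Laval nozzles with a sonic throat (Theorem \ref{lavalthm}). We do not treat wide nozzles, incoming swirl, or competitors without axial symmetry.

The proof rests on the following observation. An oblique shock produces less entropy than a normal one, and conservation of axial momentum bounds this deficit by the radial kinetic energy on \emph{any} cross-section behind the shock. Conservation of radial momentum bounds the integral of that energy over the length of the nozzle. In a long nozzle the two bounds force the shock to be almost normal. We then apply the same two laws to the difference between the given solution and a regular solution whose shock meets the wall at the same place, and the difference vanishes. This step is modeled on the relative entropy method of Dafermos and DiPerna \cite{Da,Di}. In a subsonic flow the relative flux has no sign, and we use it in the manner of a Rellich identity.

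Two further arguments are needed. The quadratic form given by the radial momentum equation is not positive near the axis, and we control the set where it fails by comparison with parallel flows. Also, the length of the nozzle is of no use if the shock stands next to the exit. That case is settled by following the flow angle along the level curves of the pressure, which takes the place of the planar maximum principles of \cite{FLY}.

Section \ref{sec2} contains the problem and the theorems. In Section \ref{sec3} we construct the regular solutions used for comparison. That construction is perturbative and auxiliary. In Section \ref{sec4} we locate the shock of an arbitrary solution, and in Section \ref{sec5} we prove uniqueness. De Laval nozzles are treated in the Appendix.

\section{Problem and Theorem}\label{sec2}

\subsection{Preliminary}
The steady full Euler system for a polytropic gas with exponent $\gamma>1$ is
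\begin{equation}\label{euler}
\Div(\rho\bu)=0,\qquad \Div(\rho\bu\otimes\bu+p\mathbb I)=0,\qquad \Div(\rho\bu B)=0,
\end{equation}
where $B=\frac12|\bu|^2+\frac{\gamma p}{(\gamma-1)\rho}$. We call $S=p/\rho^\gamma$ the entropy, and $M=|\bu|/\sqrt{\gamma p/\rho}$ is the Mach number. On a shock with unit normal $\bm\nu$ the Rankine--Hugoniot conditions are
\begin{equation}\label{RH}
[\rho\bu\cdot\bm\nu]=0,\qquad[\bu\times\bm\nu]=0,\qquad[\rho(\bu\cdot\bm\nu)^2+p]=0,\qquad[B]=0 .
\end{equation}

Points are written $(x,y)\in\R\times\R^2$, with $r=|y|$, and $\DD$ is the unit disk. For an axisymmetric flow without swirl we write
\[
\bu=u\be_x+v\be_r=q\be,\qquad \be=\cos\theta\,\be_x+\sin\theta\,\be_r,\qquad \bn=-\sin\theta\,\be_x+\cos\theta\,\be_r .
\]
All our flows have $B=B_0$ for a fixed $B_0>0$. Then $\rho$, the speed $q$, and $A:=1/(\rho q)$ are functions of $(p,S)$, and
\begin{equation}\label{qA}
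q_p=-A,\qquad A_p=\frac{1-M^2}{\rho q^2}A,\qquad q_S<0,\qquad A_S>0 .
\end{equation}
Let $p^*(S)<p^0(S)$ be the pressures at which $M=1$ and $q=0$. Both are constant multiples of $S^{-1/(\gamma-1)}$. Between them $A$ is strictly increasing and $q$ is strictly concave in $p$. For a $C^1$ flow with $q>0$, the system \eqref{euler} gives $\bu\cdot\nabla S=0$ and
\begin{equation}\label{intr}
\rho q^2\,\be\cdot\nabla\theta+\bn\cdot\nabla p=0,\qquad
\bn\cdot\nabla\theta+\frac{\sin\theta}{r}-\frac{1-M^2}{\rho q^2}\,\be\cdot\nabla p=0 .
\end{equation}

The next lemma is the reason why no smallness is needed.

\begin{lem}\label{lempoint}
Let $p^*(S)\le p\le p^0(S)$, $|\theta|\le\pi/2$ and $p^*(S)\le\hat p<p^0(S)$. Put $\hat q=q(\hat p,S)$, $\hat A=A(\hat p,S)$ and
\[
\mathcal E(p,\theta;\hat p)=(p-\hat p)(1-\hat A\rho u)+\tfrac34\rho v^2 .
\]
Then
\begin{equation}\label{point1}
\mathcal E\ge\tfrac1{12}\rho v^2,\qquad \rho u(u-\hat q)+p-\hat p\ge-2\rho v^2 .
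\end{equation}
If $(\hat p,S)$ ranges over a compact subset of $\{p^*(S)<\hat p<p^0(S)\}$, there is $c>0$ such that
\begin{equation}\label{point2}
\mathcal E\ge c(|p-\hat p|^2+\theta^2),\qquad u-\hat q+\hat A(p-\hat p)\le-c(|p-\hat p|^2+\theta^2),
\end{equation}
and \eqref{point2} holds even for $|\theta|\le\pi/2+c$.
\end{lem}

\begin{proof}
At fixed $S$ we have $dp=-\rho q\,dq$. Since $M\le1$, the density at speed $tq$, $0\le t\le1$, is
$\rho\,(1+\frac{\gamma-1}2M^2(1-t^2))^{1/(\gamma-1)}\le\rho e^{(1-t^2)/2}$. Hence
\[
\hat p-p\le p^0(S)-p\le(\sqrt e-1)\rho q^2\le\tfrac23\rho q^2 .
\]
As $1-\cos\theta\le\sin^2\theta$, we get $(1-\cos\theta)(p-\hat p)\ge-\frac23\rho v^2$. Now write
\begin{align*}
(p-\hat p)(1-\hat A\rho u)&=\cos\theta\,(p-\hat p)(1-\hat A\rho q)+(1-\cos\theta)(p-\hat p),\\
\rho u(u-\hat q)+p-\hat p&=\cos\theta\,\big(\rho q(q-\hat q)+p-\hat p\big)+(1-\cos\theta)(p-\hat p-\rho q^2\cos\theta).
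\end{align*}
The first terms on the right are nonnegative, because $A$ is increasing and $q$ is concave. This proves \eqref{point1}.

If $\mathcal E=0$, then $v=0$. The case $q=0$ gives $\mathcal E=p^0(S)-\hat p>0$, so $\theta=0$, and then $p=\hat p$. By strict concavity of $q$, the second function in \eqref{point2} is negative except at $(p,\theta)=(\hat p,0)$. Both functions have a definite Hessian at that point, so \eqref{point2} follows by compactness.
\end{proof}

\subsection{Quasi-one-dimensional transonic shock solution}
Fix $S_{in}>0$ and $K>2$. A profile is a function $h>0$ on $[0,1]$ with
\begin{equation}\label{hyph}
\|h\|_{C^4}\le K,\qquad h'\ge1/K,\qquad h(0)^2\ge A(p^*(S_{in}),S_{in})+1/K .
\end{equation}
The last condition says that the entrance is wider than a sonic throat for the mass flux $\pi$. We call $(\gamma,B_0,S_{in},K)$ \emph{the data}. Positive constants $c$, $C$, and those implicit in $O(\cdot)$, depend only on the data unless we say otherwise.

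The quasi-one-dimensional supersonic flow has $\theta=0$, $S=S_{in}$, and the pressure $p<p^*(S_{in})$ for which $A(p,S_{in})=h(t)^2$. Denote its state $(\rho,\bu,p)$ by $U_0^-(t)$. A normal shock at $t=\tau$ raises the entropy to a value $S^\tau$. Behind it the pressure $p^\tau(t)$ is the subsonic root of
\[
A(p^\tau(t),S^\tau)=h(t)^2 ,
\]
which is defined for all $t\in[0,1]$ with $t\ge\tau-c$. The exit pressure is $P(\tau):=p^\tau(1)$. The Mach number of $U^-_0$ increases with $t$, so $dS^\tau/d\tau\ge c$ by \eqref{polar} below. Then \eqref{qA} gives $P'\le-c$, as for radial flows \cite[\S2.2]{P}. The interval of Courant and Friedrichs is $(P(1),P(0))$.

\subsection{Problem}
For $\eps>0$ let
\[
\n=\{(x,y):0<x<1/\eps,\ r<h(\eps x)\},
\]
with wall $\Gam_w=\pt\n\cap\{r=h(\eps x)\}$ and exit $\Gam_{ex}=\pt\n\cap\{x=1/\eps\}$. As in \cite{P}, the supersonic flow is regarded as given. It is an axisymmetric solution $U_-=(\rho_-,\bu_-,p_-)$ of \eqref{euler} in $\n$ without swirl, tangent to $\Gam_w$, with $B=B_0$ and total mass flux $\pi$. We also fix a radial function $\varpi$ on $\R^2$, the variable part of the exit pressure. We assume
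\begin{equation}\label{hypU}
\|U_--U_0^-(\eps x)\|_{C^3(\overline\n)}+\|\varpi\|_{C^3(\R^2)}\le K\eps .
\end{equation}

\begin{problem}\label{pb}
Given a constant $p_e$, find a shock $\Gam=\overline\n\cap\{x=F(y)\}$, where $F\in C^1(\R^2)$ is radial and $0\le F<1/\eps$, and an axisymmetric solution $(\rho,\bu,p)\in C^0(\overline\Om)\cap C^1(\Om)$ of \eqref{euler} in $\Om=\n\cap\{x>F(y)\}$, such that
\begin{itemize}
\item[(i)] $\rho>0$, $p>0$, $M<1$ and $\bu\cdot\be_x>0$ in $\overline\Om$,
\item[(ii)] $U_-$ and $(\rho,\bu,p)$ satisfy \eqref{RH} on $\Gam$,
\item[(iii)] $\bu$ is tangent to $\Gam_w$,
\item[(iv)] $p=p_e+\varpi$ on $\Gam_{ex}$.
\end{itemize}
\end{problem}

\subsection{Stream function and shock position}\label{subbasic}
We collect the elementary properties of an arbitrary solution of Problem \ref{pb}. From now on $\eps$ is small in terms of the data. Let $\kappa=F'(r)$ and $\bm\nu=(\be_x-\kappa\be_r)/\sqrt{1+\kappa^2}$.

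Since $B$ and the tangential velocity do not jump, $(\bu_-\cdot\bm\nu)^2-(\bu\cdot\bm\nu)^2=|\bu_-|^2-|\bu|^2\ge c$ on $\Gam$. As $\bu_-$ is almost axial, it follows that $\bu_-\cdot\bm\nu\ge c$ and $|\kappa|\le C$, and that the upstream normal Mach number $M_\nu$ is at least $1+c$. The state behind $\Gam$ is a smooth function of $(U_-,\kappa)$. It satisfies $[v]=-\kappa[u]$ with $|[u]|\ge c$, and
\begin{equation}\label{polar}
p=\Big(1+\frac{2\gamma}{\gamma+1}(M_\nu^2-1)\Big)p_-,\quad S=\mathsf g(M_\nu^2)S_-,\quad M_\nu=M_-\cos(\theta_-+\arctan\kappa),
\end{equation}
where $\mathsf g$ is smooth, $\mathsf g(1)=1$, and $\mathsf g'>0$ on $(1,\infty)$; see \cite{CF} or \cite[\S2]{P}.

For $\eta\in\overline\DD$, the curve $y=h(\eps x)\eta$ has slope $O(\eps)$. So it crosses $\Gam$ exactly once, at $x=f(\eta)$ say, where $f\in C^1(\overline\DD)$ and $|\nabla f|\le C$. We call
\[
\tau:=\eps f|_{\pt\DD}
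\]
the \emph{shock position}. On $\Om$ we use the coordinates $(z,\eta)\in(0,1/\eps)\times\DD$ given by
\begin{equation}\label{zeta}
x=f(\eta)+(1-\eps f(\eta))z,\qquad y=h(\eps x)\eta .
\end{equation}

The stream function $\psi$ is defined on both sides of $\Gam$ by $\nabla\psi=2r\rho q\,\bn$. It is continuous and increasing in $r$, and it equals $0$ on the axis and $1$ on the wall. Since $u>0$, every streamline in $\Om$ starts on $\Gam$. Hence $B=B_0$, there is no swirl, and $S=S(\psi)$. Moreover $\rho$, $p$, $S$ lie between two positive constants, and $\psi\le Cr^2$. On $\Gam$ the measures $d\psi$ and $d\eta$ are comparable.

On $\Gam$ we have $U_-=U_0^-(\tau)+O(\eps)$. With $p_n:=p^\tau(\tau)$, \eqref{polar} gives
\begin{equation}\label{onshock}
c\kappa^2-C\eps\le S^\tau-S,\ \ p_n-p\le C(\kappa^2+\eps),\qquad |\kappa|\le C(|\theta|+\eps)\qquad\text{on }\Gam,
\end{equation}
where both bounds apply to each of $S^\tau-S$ and $p_n-p$. We deduce that
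\begin{equation}\label{nondeg}
p^*(S(\psi))+c\le p^\tau(t)\le p^0(S(\psi))-c\qquad\text{for }\psi\in[0,1],\ t\in[\tau,1].
\end{equation}
The second inequality follows from $S\le S^\tau+C\eps$. For the first it suffices to take $t=\tau$. Where $|\kappa|$ is small, $S$ is close to $S^\tau$. Elsewhere $p^*(S)<p\le p_n-c\kappa^2+C\eps$ on $\Gam$.

\subsection{Main result}

\begin{thm}\label{mainthm}
There are $\eps_0>0$ and $C$, depending only on the data, such that the following holds whenever $0<\eps\le\eps_0$ and \eqref{hyph}, \eqref{hypU} are satisfied.
\begin{itemize}
\item[(i)] If $p_e=P(\tau_*)$ with $1/K\le\tau_*\le1-1/K$, then Problem \ref{pb} has exactly one solution. Its shock position $\tau$ is a strictly decreasing function of $p_e$, and
\[
|\tau-\tau_*|+\sup_\Om\big(|p-p^{\tau_*}(\eps x)|+|\theta|+|S-S^{\tau_*}|\big)\le C\eps .
\]
\item[(ii)] If $p_e<P(1)-C\eps^{1/12}$ or $p_e>P(0)+C\eps^{1/12}$, then Problem \ref{pb} has no solution.
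\end{itemize}
\end{thm}

Since $K$ is arbitrary, (i) covers every $p_e\in(P(1),P(0))$ once $\eps$ is small.

\begin{remark}
If $h$ is linear, $\n$ is a narrow cone. The radial supersonic flow and the pressure of a radial transonic shock solution on $\Gam_{ex}$ satisfy \eqref{hypU}. So in a narrow cone the radial solution, which is the background solution of \cite{LXY10,P,WXX}, is the only solution of Problem \ref{pb} with its own boundary data.
\end{remark}

The next result shows that \eqref{hypU} is satisfied by flows that have passed through a throat. In it $P(0)$ is the subsonic root of $A(p,S_{in})=h(1)^2$.

\begin{thm}\label{lavalthm}
Let $h>0$ be real analytic on $[-1,1]$, with $th'(t)>0$ for $t\ne0$, $h''(0)>0$ and $h(0)^2=A(p^*(S_{in}),S_{in})$. For small $\eps$ there are an analytic profile $h_\eps=h+O(\eps^2)$ and an analytic solution $U_-$ of \eqref{euler} in the de Laval nozzle $\{|\eps x|<1,\ r<h_\eps(\eps x)\}$ that is tangent to the wall and passes from subsonic to supersonic speed near the throat.

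Let $P(1)<p_e<P(0)$. If $\eps$ is small enough, then Problem \ref{pb} with this $U_-$, with $\varpi=0$, and with $\Gam$ allowed anywhere in the supersonic region, has exactly one solution.
\end{thm}

We prove Theorem \ref{mainthm} in three steps.
\begin{itemize}
\item[1.] For each $\tau$ there is a regular solution with shock position $\tau$, and its exit pressure decreases strictly with $\tau$ (Proposition \ref{propfamily}).
\item[2.] Every solution has $P(\tau)$ close to $p_e$ and, unless it stands near the exit, a shock that is almost normal in the mean (Proposition \ref{proploc}).
\item[3.] Every solution is equal to the regular solution with the same shock position (Proposition \ref{proprigid}).
\end{itemize}

\section{Solutions with a prescribed shock position}\label{sec3}

Let $I=[\frac1{2K},1-\frac1{2K}]$. For a solution of Problem \ref{pb}, let $d$ be the smaller of $1$ and the distance to the two circles $\Gam\cap\Gam_w$ and $\Gam_{ex}\cap\Gam_w$. In this section the constants, and the smallness of $\eps$, also depend on a number $\beta\in(0,\frac12)$.

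\begin{prop}\label{propfamily}
For each $\tau\in I$ there are a number $\lambda(\tau)$ and a solution of Problem \ref{pb} with $p_e=\lambda(\tau)$ and shock position $\tau$, such that
\begin{equation}\label{regular}
\begin{gathered}
|p-p^\tau(\eps x)|+|S-S^\tau|+|S'(\psi)|\le C\eps,\qquad |\theta|\le C\eps r,\qquad|\kappa|\le C\eps r,\\
|\nabla p|+|\nabla\theta|\le C\eps d^{-\beta}.
\end{gathered}
\end{equation}
The function $\lambda$ is continuous and strictly decreasing, and $|\lambda-P|\le C\eps$.
\end{prop}

Fixing a point of the shock and freeing a constant in the exit pressure is a familiar device \cite{Ch}. Lagrangian coordinates based on $\sqrt\psi$ were introduced in \cite{WXX}. As in \cite{P}, we avoid the singularity on the axis by using vector fields as unknowns.

\subsection{Reformulation}
Label the streamlines by $\xi=\sqrt\psi\,y/r\in\DD$, and let $s=|\xi|$. Write
\[
y=b\,\xi,\qquad \m=\tan\theta\,\frac\xi s,\qquad a=\frac1{\rho u}=A(p,S)\sqrt{1+|\m|^2}.
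\]
For flows with $B=B_0$ and $u>0$, \eqref{euler} is equivalent in the variables $(x,\xi)$ to
\begin{equation}\label{lag}
\pt_s(s^2b^2)=2sa,\qquad b_x\,\xi=\m,\qquad (u\m)_x+b\nabla_\xi p=0,\qquad S_x=0 .
\end{equation}
The first two equations say that $s^2$ is the stream function, and the third is the radial momentum equation. The momentum equation along $\bu$ follows from the constancy of $B$ and $S$ on streamlines.

For $U_-$ we have $\xi=y\,(2\int_0^1(\rho_-u_-)(x,ty)\,t\,dt)^{1/2}$. By \eqref{hypU}, the functions $(a_-,b_-,\m_-,S_-)$ of $(x,\xi)$ are therefore within $C\eps$ of $(h(\eps x)^2,h(\eps x),0,S_{in})$ in $C^3$.

Write the shock as $x=\varphi(\xi)$, with $\varphi=\tau/\eps$ on $\pt\DD$ and $\bg=\nabla\varphi$. In this section only, define $z$ by
\[
x=\varphi+Jz,\qquad J=1-\eps\varphi,\qquad (z,\xi)\in Q:=(0,1/\eps)\times\DD .
\]
Below $\nabla$ and $\Div$ act in $\xi$ at fixed $z$, so that $\nabla x=(1-\eps z)\bg$. All scalars are radial in $\xi$, and all vector fields are radial multiples of $\xi/s$. Our unknown is $\bw=(\cA,\cB,\bg)$, where
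\begin{equation}\label{AB}
\cB=J(b\m-b_-\m_-),\qquad \cA=a-a_-+J^{-1}\cB\cdot\nabla x .
\end{equation}

A small $\bw$ determines a flow as follows. First $\bg$ gives $\varphi$, $J$ and $x$. Put
\[
b=(b_-^2+\mathcal M\cA)^{1/2},\qquad \mathcal M\cA(z,\xi):=2\int_0^1\cA(z,t\xi)\,t\,dt ,
\]
and obtain $\m$ and $a$ from \eqref{AB}. The gradient of the shock in the physical variables is
\[
\bm\kappa=\frac{b_-\bg}{a_-+b_-\m_-\cdot\bg}\bigg|_{z=0}.
\]
Let $S(\xi)$ and $\m_+(\xi)$ be the entropy and the slope of the velocity that \eqref{RH} assigns to $U_-|_{z=0}$ and $\bm\kappa$. Finally let $p$ be the subsonic root of $A(p,S)\sqrt{1+|\m|^2}=a$, and set
\[
\tilde p=p-p^\tau(\eps x),\qquad \Pi(z,\xi)=\int_0^1\frac{Ju|\m|^2}{b^2}(z,t\xi)\,\frac{dt}t .
\]
We shall solve
\begin{gather}
\cA_z=\Div\cB\ \text{ in }Q,\qquad \cA=0\ \text{ on }z=0,\qquad \cB=0\ \text{ on }s=1,\label{sys1}\\
\pt_z(u\m/b-\tilde p\nabla x)+\nabla(J\tilde p+\Pi)=0\ \text{ in }Q,\label{sys2}\\
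\tilde p-\varpi(b\xi)\ \text{ is constant on }z=1/\eps,\qquad \cB=Jb_-(\m_+-\m_-)\ \text{ on }z=0.\label{sys3}
\end{gather}

A solution of this system solves Problem \ref{pb}. Indeed, let $W=s^2(b^2-b_-^2)=2\int_0^s\cA\,s'ds'$. By \eqref{sys1}, $W_z=2\xi\cdot\cB$. In the variables $(x,\xi)$ this gives $W_x=2\xi\cdot(b\m-b_-\m_-)$ and $W_s=2s(a-a_-)$, which are the first two equations of \eqref{lag}. Given these, \eqref{sys2} is the third equation multiplied by $J/b$. Next, $b=b_-$ on $z=0$ and on $s=1$, so the flow fills $\Om$ and is tangent to the wall. On $z=0$ the state has the same direction, entropy and normal mass flux as the one given by \eqref{RH}. So it has the same $a$, and the two states coincide.

\subsection{Linear boundary value problem}
Let $\alpha=1-\beta$ and $\varrho(z)=\tanh z\,\tanh(1/\eps-z)$. The vector fields $Z_0=\varrho\,\pt_z$ and $Z_j=(1-s^2)\pt_{\xi_j}$, $j=1,2$, generate flows $\Theta^j_t$ of $\overline Q$. Let $\mathcal X$ be the space of $w\in C^\alpha(\overline Q)\cap C^1(Q)$ with
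\[
\|w\|:=\|w\|_{C^\alpha(\overline Q)}+\sum_{j=0}^2\|Z_jw\|_{C^\alpha(\overline Q)}<\infty .
\]
It is a Banach algebra, and composition with a $C^3$ function is locally Lipschitz on it. The constants do not depend on $\eps$.

\begin{lem}\label{lemX}
For $w\in\mathcal X$ we have $|w_z|\le C\varrho^{-\beta}\|w\|$, $|\nabla w|\le C(1-s)^{-\beta}\|w\|$ and $\|\mathcal Mw\|\le C\|w\|$. If $w_1,w_2\in\mathcal X$ vanish at $\xi=0$, then $\|\int_0^1(w_1w_2)(z,t\xi)\,dt/t\|\le C\|w_1\|\|w_2\|$.
\end{lem}

\begin{proof}
Consider a point where $Z_j$ has length $\delta$. In unit time $\Theta^j_t$ moves it by $O(\delta)$, so the identity $w\circ\Theta^j_1-w=\int_0^1(Z_jw)\circ\Theta^j_t\,dt$ gives $|Z_jw|\le C\delta^\alpha\|w\|$. This proves the first two bounds.

Let $w^t=w(z,t\xi)$. Then $Z_0w^t=(Z_0w)^t$, and $Z_jw^t=\frac{t(1-s^2)}{1-t^2s^2}(Z_jw)^t$ for $j=1,2$. Hence $\|w^t\|\le C(1-t)^{-\alpha}\|w\|$, which is integrable in $t$. This settles $\mathcal M$ and the part $t\ge\frac12$ of the last integral. For $t\le\frac12$, the functions $w_i^t$ and $Z_jw_i^t$ are $O(\|w_i\|)$ in $C^\alpha$ and $O(t^\alpha\|w_i\|)$ in $C^0$. Thus $\|w_1^tw_2^t\|\le Ct^\alpha\|w_1\|\|w_2\|$.
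\end{proof}

\begin{lem}\label{lemlinear}
Let $\mu_0,\mu_1,\mu_2$ be functions of $z$ with $\mu_i\ge c$ and $\|\mu_i\|_{C^2}\le C$. Let $\cR_0,\cR_1$ be scalars and $\cR_2$ a vector field in $\mathcal X$. Then \eqref{sys1} and
\[
\pt_z(\mu_2\cB+\cR_2)+\nabla(\mu_1\cA+\cR_1)=0\ \text{ in }Q,\qquad \mu_0\cA+\cR_0\ \text{ is constant on }z=1/\eps
\]
have a unique solution in $\mathcal X$, and $\|\cA\|+\|\cB\|\le C\sum_i\|\cR_i\|$.
\end{lem}

\begin{proof}
1. Let $\langle\cdot\rangle$ be the mean over $\DD$. By \eqref{sys1}, $\langle\cA\rangle=0$. So the exit condition reads $\cA=\cA_e:=(\langle\cR_0\rangle-\cR_0)/\mu_0$ on $z=1/\eps$. The pair $(\eps z\cA_e,\frac\eps2\xi\mathcal M\cA_e)$ satisfies this condition and \eqref{sys1}. Radial fields are curl free, so the remaining equation means that
\[
\mu_1\cA+\cR_1=\Psi_z,\qquad \mu_2\cB+\cR_2=-\nabla\Psi
\]
for some function $\Psi$. With $\pt=(\pt_z,\nabla)$, the problem is thus equivalent to the Neumann problem
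\begin{equation}\label{neumann}
\int_Q\mu_1^{-1}\Psi_z\chi_z+\mu_2^{-1}\nabla\Psi\cdot\nabla\chi=\int_Q\mathbf F\cdot\pt\chi\qquad\text{for all }\chi\in H^1(Q),
\end{equation}
where $\mathbf F=(\cR_1/\mu_1+\eps z\cA_e,\,-\cR_2/\mu_2-\frac\eps2\xi\mathcal M\cA_e)$. It has a solution, which is unique up to a constant and hence radial.

2. We show $\|\pt\Psi\|_{C^\alpha}\le C\|\mathbf F\|_{C^\alpha}$ for any $\mathbf F=(F_1,\mathbf F')$. Taking $\chi=\chi(z)$ gives $\langle\Psi\rangle_z=\mu_1\langle F_1\rangle$. Next take $\chi=e^{-\delta|z-z_0|}(\Psi-\langle\Psi\rangle)$ with a small fixed $\delta$, and use the Poincar\'e inequality on $\DD$. This gives $\int_{|z-z_0|<2}|\pt\Psi|^2\le C\|\mathbf F\|_{C^0}^2$ for every $z_0$.

The local Schauder estimate for the conormal problem \cite[Chapter 5]{L} bounds $\pt\Psi$ in $C^\alpha$, up to a smooth part of the boundary, by its local $L^2$ norm and $\|\mathbf F\|_{C^\alpha}$. This proves the claim away from the two ends. At an end, subtract from $\Psi$ a $C^{1,\alpha}$ function whose $z$-derivative there is $\mu_1F_1$. The new $F_1$ vanishes on that end. Reflect it oddly and reflect $\Psi$, $\mathbf F'$, $\mu_i$ evenly. Then the same estimate applies.

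3. We have $\|\pt\Theta^j_t-\mathbb I\|_{C^1}\le C|t|$ and $\|\mathbf F\circ\Theta^j_t-\mathbf F\|_{C^\alpha}\le C|t|\|\mathbf F\|$. Changing variables in \eqref{neumann}, we see that $\Psi\circ\Theta_t^j-\Psi$ solves \eqref{neumann} with a right-hand side of size $C|t|\|\mathbf F\|$ in $C^\alpha$. Apply Step 2 and let $t\to0$. This gives $\|Z_j\pt\Psi\|_{C^\alpha}\le C\|\mathbf F\|$.
\end{proof}

\subsection{Proof of Proposition \ref{propfamily}}

1. Let $t=\tau+(1-\tau)\eps z$, and let $u_0^\mp$ be the speeds before and after the normal shock at $\tau$. With $A_p$ and $q$ evaluated at $(p^\tau(t),S^\tau)$, put
\[
\mu_0=\frac1{A_p},\qquad\mu_1=\frac{1-\tau}{A_p},\qquad\mu_2=\frac{q}{(1-\tau)h(t)^2},\qquad\mu_3=(1-\tau)\Big(\frac{u_0^-}{u_0^+}-1\Big).
\]
Define $\cR_i=\cR_i(\bw,\tau)$ by
\begin{align*}
\tilde p-\varpi(b\xi)&=\mu_0\cA+\cR_0,& J\tilde p+\Pi&=\mu_1\cA+\cR_1,\\
u\m/b-\tilde p\nabla x&=\mu_2\cB+\cR_2,& Jb_-(\m_+-\m_-)|_{z=0}&=\mu_3\bg+\cR_3 .
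\end{align*}
Apart from $\varpi$ and $\Pi$, the left-hand sides are smooth functions of $\bw$, $\mathcal M\cA$, $\eps z$ and the following parameters: $\eps\varphi$, and the values of $a_-,b_-,\m_-,S_-,p^\tau(\eps\,\cdot)$ at $(x,\xi)$ and at $(\varphi,\xi)$. In $\mathcal X$, the parameters are within $C\eps$ of their quasi-one-dimensional values at $t$ and $\tau$. Since their $x$-derivatives are $O(\eps)$ in $C^2$, they are Lipschitz in $\bg$ with constant $C\eps$, and in $\tau$ with constant $C$.

For the quasi-one-dimensional values of the parameters, the left-hand sides vanish at $\bw=0$, and their differentials are the linear terms displayed. Here we use that $S$ has no term linear in $\bm\kappa$ when $\m_-=0$, and that $b$ occurs only together with a factor $\m$. The term $\varpi$ is $O(\eps)$ in $C^3$, and $\Pi$ is quadratic in $\m$ by Lemma \ref{lemX}. Hence $\|\cR_i(0,\tau)\|\le C\eps$, and on the ball $\|\bw\|\le C_1\eps$,
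\begin{equation}\label{lip}
\|\cR_i(\bw,\tau)-\cR_i(\bw',\tau')\|\le C(1+C_1)\eps\|\bw-\bw'\|+C|\tau-\tau'| .
\end{equation}
Given $\bw$, find a new $(\cA,\cB)$ from Lemma \ref{lemlinear}, and then a new $\bg$ from $\cB|_{z=0}=\mu_3\bg+\cR_3(\bw,\tau)$. For a large $C_1$ and small $\eps$ this is a contraction of the ball. Its fixed point solves \eqref{sys1}--\eqref{sys3} and is Lipschitz in $\tau$ with constant $C$. The constant $\lambda(\tau)=(p-\varpi)|_{\Gam_{ex}}$ is then Lipschitz too, and equals $P(\tau)+O(\eps)$.

2. We prove \eqref{regular}. The functions $\tilde p$, $\m$, $S-S^\tau$, $\bm\kappa$ are $O(\eps)$ in $\mathcal X$, and the map $(z,\xi)\mapsto(x,y)$ is a uniformly bi-Lipschitz $C^1$ diffeomorphism by \eqref{lag}. Lemma \ref{lemX} gives the bounds on $\theta$ and $\kappa$. The system \eqref{intr} is uniformly elliptic for this solution and $\sin\theta/r=O(\eps)$. So the derivative of $(p,\theta)$ in any one direction of the $(x,r)$-plane controls the full gradient up to $O(\eps)$. By Lemma \ref{lemX}, the gradient is at most $C\eps\min(\varrho^{-\beta},(1-s)^{-\beta})\le C\eps d^{-\beta}$.

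The angle $\vartheta=\theta_-+\arctan\kappa$ in \eqref{polar} vanishes on the axis. It also vanishes on the wall, where $\bu$ is parallel to $\bu_-$ and hence so is $\bm\nu$. Since $|\vartheta_s|\le C\eps(1-s)^{-\beta}$ and $\beta<\frac12$, we get $|\vartheta\vartheta_s|\le C\eps s$. The $s$-derivatives of $M_-$ and $S_-$ along $\Gam$ are $O(\eps s)$ by \eqref{hypU} and radial symmetry. Thus $|S_s|\le C\eps s$, that is, $|S'(\psi)|\le C\eps$.

3. Let $0<\delta\tau\le\eps^2$, and let $\delta$ denote the change of a quantity at fixed $(z,\xi)$ when $\tau$ increases by $\delta\tau$. On the shock, $S$ is a smooth function of $(a_-,\m_-,S_-,\bm\kappa)$. Here $\delta S_-=0$, and the other three arguments change by $O(\delta\tau)$. The partial derivatives of $S$ in $\m_-$ and $\bm\kappa$ are $O(\eps)$, and the one in $a_-$ is $\frac{dS^\tau}{d\tau}/(h^2)'(\tau)+O(\eps)$. Since $\varphi=\tau/\eps+O(\eps)$ and $\delta\varphi=(\eps^{-1}+O(1))\delta\tau$,
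\[
\delta a_-=\big(\eps^{-1}\pt_xa_-(\tau/\eps,\xi)+O(\eps)\big)\delta\tau .
\]
Now $\langle a_-(x,\cdot)\rangle=h(\eps x)^2$, so $\langle\delta S\rangle=(dS^\tau/d\tau+O(\eps))\delta\tau$. On the exit $\langle a\rangle=h(1)^2$. With $A_p$, $A_S$ evaluated at $(P(\tau),S^\tau)$, this gives $A_p\,\delta\lambda+A_S\langle\delta S\rangle=O(\eps\,\delta\tau)$. Hence $\delta\lambda=(P'(\tau)+O(\eps))\delta\tau<0$. \qed

\section{Location of an arbitrary shock}\label{sec4}

In this section we consider any solution of Problem \ref{pb}, with any $p_e$.

\begin{prop}\label{proploc}
The shock position satisfies $|p_e-P(\tau)|\le C\eps^{1/12}$. If $1-\tau\ge2\sqrt\eps$, then also
\begin{equation}\label{flat}
\int_0^1\big(\kappa^2+|S-S^\tau|\big)\,d\psi\le C\eps^{1/6}.
\end{equation}
\end{prop}

Here and in Section \ref{sec5}, the divergence theorem is applied to bounded fields with integrable divergence that, off the axis, are locally Lipschitz in $\Om$ and continuous on $\overline\Om$. It is justified by exhaustion.

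\subsection{Level curves of the pressure}

\begin{lem}\label{lemlevel}
We have $-C\eps\le p_e-p_n\le C(1-\tau+\eps)$.
\end{lem}

\begin{proof}
1. We work in the half plane of $(x,r)$. Let $\Om'$ be the curvilinear rectangle $\delta\le z\le1/\eps-\delta$, $|\eta|\le1-\delta$ in the coordinates \eqref{zeta}. It is bounded by the axis and by a shock side, a wall side and an exit side. On $\Gam_w$ we have $\tan\theta=\eps h'$. By \eqref{onshock} and continuity, we can choose $\delta>0$, depending on the solution, so that the following holds with $C_1$ depending on the data:
\begin{itemize}
\item $0<\theta\le C_1\eps$ on the wall side, and $|p-p_e|\le C_1\eps$ on the exit side;
\item $p\le p_n+C_1\eps$ on the shock side, and $p\ge p_n-C_1\eps$ at its two endpoints and at each of its points where $\theta=0$.
\end{itemize}

The system \eqref{intr} can be written
\[
(\theta_r,-\theta_x)=\mathbb A\nabla p-\frac{\sin\theta}r\be,\qquad \mathbb A=\frac{(1-M^2)\,\be\otimes\be+\bn\otimes\bn}{\rho q^2}.
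\]
The left-hand side is divergence free in the plane, and $\mathbb A$ is $C^1$ and positive definite. Hence $p\in W^{2,3}_{loc}$ off the axis \cite[Chapters 8, 9]{GT}. The critical values of a function of this class in the plane form a null set \cite{dP}. So do those of the $C^1$ restrictions of $p$ to the four sides. Thus for almost every $p'$, the set $\{p=p'\}\cap\Om'$ consists of finitely many closed curves and arcs, and the arcs meet the sides transversally, away from the corners.

Orient the arcs by $(-p_r,p_x)$ and let $\ell$ be arc length. Along each side, initial and terminal points alternate. Along an arc,
\begin{equation}\label{dtheta}
\frac{d\theta}{d\ell}=\frac{\mathbb A\nabla p\cdot\nabla p}{|\nabla p|}-\frac{\sin\theta}r\,\frac{\be\cdot\nabla p}{|\nabla p|}.
\end{equation}
So off the axis \emph{$\theta$ is strictly increasing at each of its zeros}. On the axis $\theta=0$ and $2\rho q^2\theta_r=(1-M^2)p_x$. Hence an arc that starts on the axis, where $p_x>0$, has $\theta>0$ throughout. An arc that ends on the axis, where $p_x<0$, has $\theta<0$ throughout.

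2. Suppose that $p_e+C_1\eps<p'<p_n-C_1\eps$ for such a $p'$. The level set avoids the exit side. Each component of $\{p<p'\}$ on the shock side is an interval on which $\theta$ has one sign, bounded by one initial and one terminal point. So the shock side carries equally many initial and terminal points with $\theta<0$, say $j$ of each. The axis carries at least one terminal point, since $p$ goes from above $p'$ to below $p'$ along it. We thus have at least $j+1$ arcs on which $\theta<0$. None of them can start on the axis or on the wall side. Only $j$ initial points remain, which is a contradiction. Hence $p_e\ge p_n-2C_1\eps$.

3. Now let $p_n+C_1\eps<p'<p_e-C_1\eps$. The level set avoids the shock side and the exit side, and some arc starts on the axis. It has $\theta>0$, so it ends on the wall side. On its last piece of length $h(0)/4$ we have $r\ge h(0)/2$, and $\mathbb A\ge c$ by \eqref{nondeg}. There \eqref{dtheta} gives $d\theta/d\ell\ge c|\nabla p|-C\theta$. Since $\theta>0$ at the beginning of this piece and $\theta\le C_1\eps$ at its end, $\int|\nabla p|\,d\ell\le C\eps$ on it. By the Cauchy--Schwarz inequality, $\int_{\{p=p'\}}|\nabla p|^{-1}d\ell\ge c/\eps$. The coarea formula now gives
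\[
\frac c\eps\,(p_e-p_n-2C_1\eps)\le\operatorname{area}(\Om')\le C\Big(1+\frac{1-\tau}\eps\Big).\qedhere
\]
\end{proof}

\subsection{Comparison with parallel flows}
Let $\hat p$ be a constant, let $Y$ and $H$ be $C^1$ functions of one variable, and put $\zeta=r^2-Y(\psi)$. From $\Div(\rho v\bu)=-p_r$ and $\bu\cdot\nabla\psi=0$ we obtain
\begin{equation}\label{parallel}
\Div\Big(\frac{H(\zeta)}{2r}\big(\rho v\bu+(p-\hat p)\be_r\big)\Big)
=H'(\zeta)\big((p-\hat p)(1-Y'\rho u)+\rho v^2\big)-\frac{H(\zeta)}{2r^2}\rho v^2 .
\end{equation}
If $Y'=A(\hat p,S(\psi))$, then $r^2=Y(\psi)$ describes a parallel flow with the entropy of the given solution. In that case the right-hand side is at least $H'\mathcal E(p,\theta;\hat p)$ wherever $H\le\frac12r^2H'$.

\begin{lem}\label{lemsection}
Let $\max_\Gam x\le x_1\le1/\eps-\eps^{-1/2}$. Then some cross-section $\{x=x_2\}$ with $x_1\le x_2\le x_1+\eps^{-1/2}$ satisfies $\int\rho v^2dy\le C\eps^{1/6}$.
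\end{lem}

\begin{proof}
Let $p^\circ=\min_\psi p^0(S(\psi))$. By \eqref{onshock} and \eqref{nondeg}, the number $p'=p_n-c$ satisfies
\begin{equation}\label{pprime}
\max_\psi p^*(S(\psi))\le p'\le p^\circ-c,\qquad\int_0^1A(p',S)\,d\psi\le h(\eps x_1)^2 .
\end{equation}
If $\int_0^1A(\hat p,S)\,d\psi=h(\eps x_1)^2$ for some $\hat p\in[p',p^\circ)$, take this $\hat p$ and put $j=0$. Otherwise take $\hat p=p^\circ-\eps$ and a continuous $j(\psi)\ge0$, supported where $p^0(S(\psi))<\hat p+2\eps$, with $\int_0^1(A(\hat p,S)+j)\,d\psi=h(\eps x_1)^2$. In both cases $(p-\hat p)j\le2\eps j$. Use \eqref{parallel} with
\[
Y(\psi)=\int_0^\psi(A(\hat p,S)+j),\qquad H(\zeta)=\zeta+\zeta^3/\delta^2,\qquad\delta=\eps^{1/6}.
\]
We have $\zeta\le r^2$. Also $H/H'\le\zeta$ for $\zeta\ge0$, and $H/H'\le\zeta/2$ for $\zeta\ge\delta$. So $H\le\frac12r^2H'$ unless $r^2<2\delta$, and in that region $H\le5r^2$. Since $1\le H'\le C\delta^{-2}$, \eqref{point1} shows that the right-hand side of \eqref{parallel} is at least
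\[
\tfrac1{12}\rho v^2-C\mathbf 1_{\{r^2<2\delta\}}-C\eps\delta^{-2}j\rho u .
\]
Integrate over $x_1<x<x_1+\eps^{-1/2}$, noting that $\int j\rho u\,dy=\pi\int j\,d\psi\le C$. The two ends contribute $O(\delta^{-2})$. On the wall $\zeta=O(\sqrt\eps)$, so the wall contributes $O(1)$. The mean of $\int\rho v^2dy$ over the interval is therefore at most $C(\delta+\sqrt\eps\,\delta^{-2})\le C\eps^{1/6}$.
\end{proof}

\subsection{Proof of Proposition \ref{proploc}}
If $1-\tau<2\sqrt\eps$, then $|p_n-P(\tau)|\le C\sqrt\eps$ and Lemma \ref{lemlevel} gives the result. Let $1-\tau\ge2\sqrt\eps$.

1. By \eqref{euler} and \eqref{RH}, the momentum flux $\int(\rho u^2+p)\,dy$ through a cross-section changes with $x$ at the rate $O(\eps)$, also across the shock. So does the area. Compare the section $x=\min_\Gam x$ with the section given by Lemma \ref{lemsection} for $x_1=\max_\Gam x$. By the normal shock relations, on the latter
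\[
\frac1\pi\int(\rho u^2+p-p_n)\,dy=q(p_n,S^\tau)+O(\sqrt\eps).
\]
By \eqref{point1} with $\hat p=p_n$, the left-hand side is at least $\int_0^1q(p_n,S)\,d\psi-C\eps^{1/6}$. By \eqref{onshock}, $q(p_n,S)-q(p_n,S^\tau)\ge c\kappa^2-C\eps$. This bounds $\int\kappa^2d\psi$, and \eqref{flat} follows from \eqref{onshock}.

2. Let $\hat p=P(\tau)$. Apply \eqref{point1} on the section given by Lemma \ref{lemsection} for $x_1=1/\eps-\eps^{-1/2}$. The integral $\int\rho u\,q(\hat p,S)\,dy$ is the same on all sections, so
\[
\int_{\Gam_{ex}}\big(\rho u(u-\hat q)+p-\hat p\big)dy\ge-C\eps^{1/6}.
\]
By \eqref{point2}, the integrand is at most $-c\rho u(p-\hat p)^2+(p-\hat p)(1-\hat A\rho u)$. As $p=p_e+O(\eps)$ on $\Gam_{ex}$, we obtain
\begin{equation}\label{exitest}
(p_e-\hat p)^2\le C\eps^{1/6}+C\Big|h(1)^2-\int_0^1A(\hat p,S)\,d\psi\Big| .
\end{equation}
Since $h(1)^2=A(\hat p,S^\tau)$, the right-hand side is $O(\eps^{1/6})$ by \eqref{flat}. \qed

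\section{Determination of a solution by its shock position}\label{sec5}

\begin{prop}\label{proprigid}
There is $\beta\in(0,\frac12)$, depending on the data, with the following property. If $\eps$ is small, every solution of Problem \ref{pb} with shock position $\tau\in I$ coincides with the solution given by Proposition \ref{propfamily}. In particular $p_e=\lambda(\tau)$.
\end{prop}

Fix such a solution, and mark with a bar the solution of Proposition \ref{propfamily} with the same $\tau$. The constants $c$, $C$ may depend on $\beta$. The constants $c_0$, $C_0$ do not, provided that $\eps$ is small in terms of $\beta$.

\subsection{The difference of two solutions}
Since $\tau\in I$, the coordinates \eqref{zeta} are uniformly bi-Lipschitz. Let $\Sigma_z$ be their level surfaces, so that $\Sigma_0=\Gam$ and $\Sigma_{1/\eps}=\Gam_{ex}$. Put
\[
k=|f-\bar f|+|\nabla(f-\bar f)|,\qquad N=\|\nabla(f-\bar f)\|_{L^2(\DD)},\qquad N_1=\int_0^1|S-\bar S|\,d\psi .
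\]
We have $k\le C$. Since $f=\bar f$ on $\pt\DD$, we have $\|k\|_{L^2(\DD)}\le CN$. By \eqref{flat}, $N\le C\eps^{1/12}$.

Let $\Phi$ send a point of $\Om$ to the point with the same coordinates $(z,\eta)$ for the barred solution. It is uniformly bi-Lipschitz, and it is the identity on the wall and on the exit. Its components are $\bar x=x-(1-\eps z)(f-\bar f)$ and $\bar r=|\eta|h(\eps\bar x)$. Hence
\begin{equation}\label{Phi}
|\bar x-x|+|\nabla(\bar x-x)|\le Ck,\qquad|\bar r/r-1|+|\nabla(\bar r-r)|\le C\eps k .
\end{equation}
Set
\[
(\hat p,\hat\theta,\hat\psi)=(\bar p,\bar\theta,\bar\psi)\circ\Phi,\qquad\dot p=p-\hat p,\qquad\dot\theta=\theta-\hat\theta,\qquad D=|\dot p|+|\dot\theta| .
\]
The quantities $\hat\rho,\hat q,\hat A,\hat v,\hat\be,\hat\bn$ are computed from $(\hat p,\hat\theta,S)$, \emph{with the entropy of the given solution}. By \eqref{nondeg} and \eqref{regular}, $(\hat p,S)$ stays in a compact set as in Lemma \ref{lempoint}. Consequently, a bounded function of the state that is smooth where $q>0$ has Taylor remainders $O(D)$ and $O(D^2)$ about $(\hat p,\hat\theta,S)$, whether or not $D$ is small. We use this without further comment.

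Define
\[
Y(x,\psi)=\int_0^\psi A(p^\tau(\eps x),S(\psi'))\,d\psi',
\]
and define $\bar Y$ in the same way with $\bar S$. The displacement of the streamlines is measured by
\[
\zeta=\bar Y(x,\hat\psi)-Y(x,\psi)+\big(Y(x,1)-\bar Y(x,1)\big)\hat\psi,\qquad G=\frac\zeta{2r}.
\]
Both vanish on the wall. Finally let $\omega=d^{-\beta}$, $\sigma=k+|S(\psi)-\bar S(\psi)|+|G|+N$, and
\[
E=\int_\Om\omega\Big(D^2+|\nabla G|^2+\frac{G^2}{r^2}+\frac{G^2}{d^2}\Big),\qquad\Lambda^2=N^2+\int_{\Gam_{ex}}\rho uD^2dy .
\]

\begin{lem}\label{lemdiff}
On $\Gam$ we have $D\le Ck$, and
\begin{equation}\label{N1}
N_1\le C\eps^{1/12}N .
\end{equation}
In $\Om$ we have
\begin{gather}
\zeta=(1+O(\eps^{1/6}))r^2-Y(x,\psi),\qquad|\psi-\hat\psi|\le Cr(|G|+N),\label{zeta0}\\
\frac{\nabla\zeta}{2r}=\hat\bn-\hat A\rho q\,\bn+O(\eps D+\eps\sigma+N_1).\label{zeta1}
\end{gather}
In particular $|\nabla G|+|G|/r\le C$ and $E<\infty$. The quantities $\nabla\hat p$, $\nabla\hat\theta$, $\hat\theta/r$ are $O(\eps\omega)$, and $(\hat p,\hat\theta,S)$ satisfies both equations \eqref{intr} up to an error $O(\eps\omega\sigma)$. Moreover
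\begin{equation}\label{sigma}
\int_\Om\omega\sigma^2\le C(E+N^2/\eps).
\end{equation}
\end{lem}

\begin{proof}
1. Compare a point of $\Gam$ with its image under $\Phi$. The upstream states differ by $O(\eps k)$, while $\kappa-\bar\kappa$ and $\psi-\hat\psi$ are $O(k)$. This gives $D\le Ck$. By \eqref{polar}, the $\kappa$-derivative of $S$ at $\bar\kappa$ is $O(\eps)$. Using also $|\bar S'|\le C\eps$, we find $|S(\psi)-\bar S(\psi)|\le C(\eps k+k^2)$ on $\Gam$. Hence $\|S-\bar S\|_{L^2(0,1)}\le CN$ and $N_1\le C(\eps+N)N$, which gives \eqref{N1}.

2. By \eqref{regular}, $\hat\psi=(h(\eps x)^{-2}+O(\eps))r^2$ and $\bar Y_\psi=h(\eps x)^2+O(\eps)$. As $N_1\le C\eps^{1/6}$, the first part of \eqref{zeta0} follows. The second follows from $\bar Y_\psi\ge c$ and
\[
\int_0^\psi|S-\bar S|\le C\sqrt\psi\,N\le CrN .
\]
By the same bounds, the explicit dependence of $\zeta$ on $x$ contributes $O(\eps r\sigma)$ to $\nabla\zeta$. Let $\tilde S=\bar S(\hat\psi)$, so that $|S-\tilde S|\le C\sigma$. By \eqref{Phi} and $\bar\psi_x=O(\eps r)$, we have $\nabla\hat\psi=2r(\hat\bn/A(\hat p,\tilde S)+O(\eps k))$. With $p^\tau=p^\tau(\eps x)$ it follows that
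\[
\frac{\nabla\zeta}{2r}=\frac{A(p^\tau,\tilde S)}{A(\hat p,\tilde S)}\hat\bn-\frac{A(p^\tau,S)}{A(\hat p,S)}\hat A\rho q\,\bn+O(\eps\sigma+N_1).
\]
Since $\hat p=p^\tau+O(\eps)$, the two quotients are $1+O(\eps)$ and differ by $O(\eps\sigma)$. Also $\hat\bn-\hat A\rho q\,\bn=O(D)$. This proves \eqref{zeta1}.

3. By \eqref{regular} and \eqref{Phi}, the quantities $\nabla\hat p$, $\nabla\hat\theta$, $\sin\hat\theta/r$ are $O(\eps\omega)$, and they differ by $O(\eps\omega k)$ from those of the barred solution at the image point. The barred solution satisfies \eqref{intr}, and replacing $\tilde S$ by $S$ in the coefficients costs $O(\eps\omega\sigma)$.

4. In \eqref{sigma} only the term $|S(\psi)-\bar S(\psi)|$ needs comment. We have $1\le C(\rho u+D^2)$ and $\rho u\,dx\,dy=\pi\,dx\,d\psi$. Also $\int\omega\,dx\le C/\eps$ along each streamline, because $d\ge\min(1,|x-\tau/\eps|,1/\eps-x)$. So this term contributes at most $C(E+N^2/\eps)$.
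\end{proof}

We shall use two standard inequalities. Let $\phi$ be axisymmetric, with $\phi=O(r^2)$ and $\phi=0$ on the wall. On $\Sigma_z$, its derivative with respect to $r^2$ is at most $C_0|\nabla\phi|/r$. Hardy's inequality in the variable $r^2$, applied at both ends, gives
\begin{equation}\label{hardy}
\int\Big(\Big|\nabla\frac\phi r\Big|^2+\frac{\phi^2}{r^4}+\frac{\phi^2}{r^2d^2}\Big)\le C_0\int\frac{|\nabla\phi|^2}{r^2}
\end{equation}
on any slab $\{z_1<z<z_2\}$. Next, $\omega\le1/d$ and $|\nabla\omega|\le\beta\omega/d$. So the $W^{1,1}$ trace inequality on a slab of unit width gives
\begin{equation}\label{trace}
\int_{\Sigma_z}\omega^2G^2\le CE\qquad\text{for }0\le z\le1/\eps .
\end{equation}

\subsection{The radial momentum equation}
Let $\Om_b=\{\zeta>r^2/2\}$ and
\[
\mathbf J=\rho(v-\hat v)\bu+\dot p\,\be_r .
\]
Then $|\mathbf J|\le C_0D$. On $\Gam_{ex}$ we have $|\mathbf J\cdot\be_x|\le C\rho uD$. So the normal component of $\mathbf J$ is $O(\Lambda)$ in $L^2(\Gam)$ and in $L^2(\Gam_{ex})$.

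\begin{lem}\label{lemenergy}
If $\beta$ is small in terms of the data, then $E\le C(\Lambda^2+N_1^2/\eps+|\Om_b|)$.
\end{lem}

\begin{proof}
From $\Div(\rho v\bu)=-p_r$ we get
\begin{equation}\label{divJ}
\Div(G\mathbf J)=\rho(v-\hat v)\,\bu\cdot\nabla G+\dot p\,\frac{\zeta_r}{2r}-G\,(\hat p_r+\rho\bu\cdot\nabla\hat v).
\end{equation}
Since $\bu\cdot\nabla S=0$ and $\rho\bu=\hat\be/\hat A+O(D)$, Lemma \ref{lemdiff} gives
\[
\hat p_r+\rho\bu\cdot\nabla\hat v=\cos\hat\theta\,\big(\hat\rho\hat q^2\hat\be\cdot\nabla\hat\theta+\hat\bn\cdot\nabla\hat p\big)+O(\eps\omega D)=O(\eps\omega(D+\sigma)).
\]
Let $R=\eps D+\eps\sigma+N_1$. From \eqref{zeta1} and $\hat\theta=O(\eps r)$ we obtain $v-\hat v=q\sin\dot\theta+O(\eps D)$ and
\[
\bu\cdot\nabla G=\Big(1-\frac\zeta{2r^2}\Big)q\sin\dot\theta+O(R),\qquad\frac{\zeta_r}{2r}=1-\hat A\rho q\cos\dot\theta+O(R).
\]
Thus the main part of \eqref{divJ} is
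\[
\mathcal E(p,\dot\theta;\hat p)+\Big(\frac14-\frac\zeta{2r^2}\Big)\rho q^2\sin^2\dot\theta .
\]
As $|\dot\theta|\le\pi/2+C\eps$, \eqref{point2} gives
\[
\Div(G\mathbf J)\ge c_0D^2-C\mathbf 1_{\Om_b}-C(D+|G|/d)R .
\]
By \eqref{sigma}, the number $R_*=(\int_\Om\omega R^2)^{1/2}$ satisfies $R_*^2\le C(\eps^2E+\eps N^2+N_1^2/\eps)$. The set $\Om_b$ stays at a distance $c$ from the wall, since $\zeta$ is Lipschitz and vanishes there. So $\omega\le C$ on $\Om_b$.

Multiply the last inequality by $\omega$ and integrate by parts. The boundary terms are $O(\Lambda\sqrt E)$ by \eqref{trace}, and we obtain
\[
c_0\int_\Om\omega D^2\le C_0\beta E+C(\Lambda+R_*)\sqrt E+C|\Om_b| .
\]
On the other hand, \eqref{hardy} with $\phi=\omega^{1/2}\zeta$ and \eqref{zeta1} give
\[
E\le C_0\int_\Om\omega D^2+C_0\beta^2E+CR_*^2 .
\]
The lemma follows by taking first $\beta$ and then $\eps$ small.
\end{proof}

From now on $\beta$ is fixed. Put $L^2=\Lambda^2+\eps E$.

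\begin{lem}\label{lembad}
We have $|\Om_b|\le C\eps^{-3/4}L^2$.
\end{lem}

\begin{proof}
1. Let $\delta>0$ be a small constant depending on the data. Choose $0=z_0<z_1<\dots<z_n=1/\eps$ with $\delta/2\le\eps(z_{i+1}-z_i)\le2\delta$, and with $\int_{\Sigma_{z_i}}D^2\le C\eps E$ for $0<i<n$. Then the normal component of $\mathbf J$ is $O(L)$ in $L^2(\Sigma_{z_i})$ for every $i$. Since $n\le C$, it suffices to consider one slab $\Om_i=\{z_i<z<z_{i+1}\}$.

Let $p^\sharp=\delta+\sup_{\Om_i}p^\tau(\eps x)$, and put
\[
Y^\sharp(\psi)=\int_0^\psi A(p^\sharp,S),\qquad\zeta^\sharp=r^2-Y^\sharp(\psi).
\]
By \eqref{nondeg}, for small $\delta$ the pair $(p^\sharp,S)$ stays in a compact set as in Lemma \ref{lempoint}, and $(1+c)Y\le Y^\sharp\le\frac32Y$ in $\Om_i$. Then \eqref{zeta0} shows that in $\Om_i$
\begin{equation}\label{sharp}
\zeta^\sharp\ge r^2/10\ \text{ on }\Om_b,\qquad G\ge cr\ \text{ on }\{\zeta^\sharp>0\}.
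\end{equation}
In particular $\zeta^\sharp\le0$ on the wall. If $\zeta^\sharp>0$ at a point of $\Sigma_z$ with radius $r$, then $\int_{\Sigma_z}G^2\ge cr^4$, because $G$ is Lipschitz. By \eqref{trace}, the set $\{\zeta^\sharp>0\}$ therefore lies in $\{r\le r_0\}$, where $r_0^2=C\sqrt E$.

2. Use \eqref{parallel} with $p^\sharp$, $Y^\sharp$ and $H=(\zeta^\sharp_+)^2$. Since $\zeta^\sharp\le r^2$, we have $H\le\frac12r^2H'$ everywhere. Also
\[
\frac{\nabla\zeta^\sharp}{2r}=\be_r-A(p^\sharp,S)\rho q\,\bn=O(|p-p^\sharp|+|\theta|).
\]
So by \eqref{point2} the right-hand side of \eqref{parallel} is at least $c\,\zeta_+^\sharp|\nabla\zeta^\sharp|^2/r^2$. Let
\[
G^\sharp=\frac{(\zeta^\sharp_+)^{3/2}}r,\qquad E^\sharp=\int_{\Om_i}\Big(|\nabla G^\sharp|^2+\frac{(G^\sharp)^2}{r^2}\Big).
\]
By \eqref{hardy}, the integral of the right-hand side of \eqref{parallel} over $\Om_i$ is at least $cE^\sharp$.

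Now consider the flux through $\Sigma=\Sigma_{z_i}$ or $\Sigma_{z_{i+1}}$. By \eqref{regular}, both $\hat v$ and the radial component of the normal to $\Sigma$ are $O(k+\eps r)$. So the normal component of $\rho v\bu+(p-p^\sharp)\be_r$ differs from that of $\mathbf J$ by $O(k+\eps r)$. Its norm in $L^2(\Sigma\cap\{r\le r_0\})$ is at most $C(L+\eps r_0^2)\le CL$. Next, $H/r=(G^\sharp)^{4/3}r^{1/3}$. H\"older's inequality and the trace embedding of $H^1$ into $L^4(\Sigma)$ give
\[
\|H/r\|_{L^2(\Sigma)}\le\|G^\sharp\|_{L^4(\Sigma)}^{4/3}\,\|r^{1/3}\|_{L^6(\Sigma\cap\{r\le r_0\})}\le C(E^\sharp)^{2/3}r_0^{2/3}.
\]
Hence $E^\sharp\le CL(E^\sharp)^{2/3}r_0^{2/3}$, that is,
\[
E^\sharp\le CL^3\sqrt E\le C\eps^{-1/2}L^4 .
\]

3. By \eqref{sharp}, $(G^\sharp)^2/r^2\ge cr^2$ on $\Om_b$. A planar set of area $\mathsf a$ satisfies $\int r^2dy\ge\mathsf a^2/(2\pi)$. Therefore $\int_{z_i}^{z_{i+1}}|\Om_b\cap\Sigma_z|^2dz\le CE^\sharp$. The Cauchy--Schwarz inequality gives $|\Om_b\cap\Om_i|\le C(E^\sharp/\eps)^{1/2}\le C\eps^{-3/4}L^2$.
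\end{proof}

\subsection{The axial momentum equation}

\begin{lem}\label{lemrellich}
We have $\Lambda^2\le C(\eps E+N_1^2)$.
\end{lem}

\begin{proof}
1. Define the relative momentum flux
\[
\mathbf T=\rho(\bu\cdot\hat\be-\hat q)\bu+\dot p\,\hat\be .
\]
It is tangent to the wall, and $\mathbf T=O(D^2)$ because $q_p=-A$. By \eqref{euler} and $\bu\cdot\nabla S=0$,
\[
\Div\mathbf T=\rho q^2\sin\dot\theta\;\be\cdot\nabla\hat\theta+\dot p\Big(\hat\bn\cdot\nabla\hat\theta+\frac{\sin\hat\theta}r\Big)+(\hat A\rho\bu-\hat\be)\cdot\nabla\hat p .
\]
Expand the right-hand side in $(\dot\theta,\dot p)$. There is no constant term. The coefficients of $\dot\theta$ and $\dot p$ are the left-hand sides of \eqref{intr} for $(\hat p,\hat\theta,S)$. So Lemma \ref{lemdiff} gives $|\Div\mathbf T|\le C\eps\omega(D^2+\sigma D)$. Apply the divergence theorem to $(1-2\eps z)\mathbf T$ and use \eqref{sigma}:
\begin{equation}\label{rellich}
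-\int_\Gam\mathbf T\cdot\bm\nu-\int_{\Gam_{ex}}\mathbf T\cdot\be_x\le C\big(\eps E+N\sqrt{\eps E}\big).
\end{equation}

2. We estimate the integral over $\Gam$. For an upstream state $U$ and slopes $\kappa,\bar\kappa$, let $\mathcal T(U,\kappa,\bar\kappa)$ be the value of $\mathbf T\cdot\bm\nu$ when $(p,\theta,S)$ and $\bm\nu$ belong to the shock $(U,\kappa)$, and $(\hat p,\hat\theta)$ belongs to the shock $(U,\bar\kappa)$. This function is smooth and $O(|\kappa-\bar\kappa|^2)$, so $\mathcal T/(\kappa-\bar\kappa)^2$ is continuous.

Take $U=U_0^-(\tau)$ and $\bar\kappa=0$, so that $\hat p=p_n$ and $\hat\be=\be_x$. Let $\kappa$ be any slope for which the downstream state is not supersonic. The mass and momentum fluxes are continuous across the shock, and $\rho_-\bu_-\cdot\bm\nu=\rho_-u_-\,\be_x\cdot\bm\nu$. Hence
\[
\mathcal T=\rho_-\bu_-\cdot\bm\nu\,\Big(u_-+\frac{p_--p_n}{\rho_-u_-}-q(p_n,S)\Big)
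=\rho_-\bu_-\cdot\bm\nu\,\big(q(p_n,S^\tau)-q(p_n,S)\big)\le-c\kappa^2 .
\]
These triples $(U,\kappa,\bar\kappa)$ form a compact set. The triples that occur on $\Gam$ approach it uniformly as $\eps\to0$, so they satisfy $\mathcal T\le-c(\kappa-\bar\kappa)^2$.

The actual pair $(\hat p,\hat\theta)$ comes from the upstream state $U_-\circ\Phi=U_-+O(\eps k)$. Since $\mathbf T$ vanishes to second order at $D=0$, this changes $\mathbf T$ by $O(\eps k^2)$. Finally, if $f'$ is the radial derivative of $f$, then $\kappa=f'/(h+\eps h'|\eta|f')$. Thus $|\nabla(f-\bar f)|\le C(|\kappa-\bar\kappa|+\eps k)$. We conclude that
\[
-\int_\Gam\mathbf T\cdot\bm\nu\ge cN^2 .
\]

3. On $\Gam_{ex}$ the difference $\dot p=p_e-\lambda(\tau)$ is constant, and $|\dot p|\le\Lambda$. By \eqref{point2},
\[
\mathbf T\cdot\be_x=\rho u(q\cos\dot\theta-\hat q)+\dot p\cos\hat\theta\le-c\rho uD^2+\dot p\,(\cos\hat\theta-\hat A\rho u).
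\]
Let $V(p,\psi)=\int_0^\psi A(p,\bar S)$. On $\Gam_{ex}$ we have $2r\cos\hat\theta=V_\psi(\hat p,\hat\psi)\hat\psi_r$ and $2r\hat A\rho u=A(\hat p,S(\psi))\psi_r$. Replace $S$ by $\bar S$ and integrate by parts, using $\psi=\hat\psi$ on the axis and on the wall. This gives
\[
\int_{\Gam_{ex}}(\cos\hat\theta-\hat A\rho u)\,dy=\pi\int_0^{h(1)}\big(V_p(\hat p,\psi)-V_p(\hat p,\hat\psi)\big)\hat p_r\,dr+O(N_1).
\]
Here $\hat p_r=\varpi'=O(\eps)$. By \eqref{zeta0} and \eqref{trace}, the right-hand side is $O(\eps\sqrt E+\eps N+N_1)$.

Inserting Steps 2 and 3 into \eqref{rellich}, we obtain $c\Lambda^2\le C\eps E+C\Lambda(\sqrt{\eps E}+\eps\Lambda+N_1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proprigid}]
By Lemma \ref{lemrellich} and Lemma \ref{lemenergy}, and then by \eqref{N1} and Lemma \ref{lembad},
\[
L^2\le C(\eps E+N_1^2)\le C(\eps\Lambda^2+N_1^2+\eps|\Om_b|)\le C\eps^{1/6}L^2 .
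\]
Hence $L=0$ for small $\eps$. Then $f=\bar f$, and $\Phi$ is the identity. Since $E=0$, we have $(p,\theta)=(\bar p,\bar\theta)$, and $\psi=\bar\psi$ by \eqref{zeta0}. Finally $S=\bar S$ by \eqref{N1}.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Part (ii) follows from Proposition \ref{proploc}. Let $p_e=P(\tau_*)$ be as in (i).

\emph{Existence.} Since $P'\le-c$, Proposition \ref{propfamily} gives exactly one $\tau\in I$ with $\lambda(\tau)=p_e$. It satisfies $|\tau-\tau_*|\le C\eps$ and decreases strictly with $p_e$. The corresponding solution obeys the stated estimate by \eqref{regular}.

\emph{Uniqueness.} Let another solution have shock position $\tau'$. By Proposition \ref{proploc}, $|\tau'-\tau_*|\le C\eps^{1/12}$, so $\tau'\in I$. By Proposition \ref{proprigid}, it is the solution of Proposition \ref{propfamily} with position $\tau'$, and $\lambda(\tau')=p_e$. Hence $\tau'=\tau$ and the two solutions coincide. \qed

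\section{Appendix}

We prove Theorem \ref{lavalthm}. The smooth flow is obtained by the classical inverse method, which goes back to Meyer and Friedrichs (see \cite[Chapter V]{CF}): one prescribes the velocity on the axis and takes a stream surface as the wall. Here the constants depend on $h$.

\begin{proof}[Proof of Theorem \ref{lavalthm}]
1. At entropy $S_{in}$, the mass flux $\rho q$ has a nondegenerate maximum at the sonic speed. The function $h^{-2}$ has a nondegenerate maximum with the same value at $t=0$. So $\rho q=h(t)^{-2}$ has an analytic solution $q=u_0(t)$ on $[-1,1]$ with $u_0'>0$.

We seek an irrotational flow with entropy $S_{in}$ and velocity $(u,v)(t,\mathsf r)$, equal to $(u_0,0)$ on the axis $\mathsf r=0$. Put $j=\rho v$. For small $j$ we can write $v=\mathcal V(u,j)$ and $\rho u=\mathcal J(u,j)$ with analytic functions $\mathcal V$, $\mathcal J$. The equations become
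\[
u_{\mathsf r}=\pt_t\mathcal V(u,j),\qquad j_{\mathsf r}+j/\mathsf r=-\pt_t\mathcal J(u,j).
\]
They determine a formal power series in $\mathsf r$. The recursion is that of the Cauchy--Kovalevskaya theorem, except that the coefficient of $\mathsf r^{n+1}$ in $j$ is divided by $n+2$ in place of $n+1$. The usual majorant therefore applies, and the series converges near $[-1,1]\times\{0\}$. By uniqueness of the series, $u$ is even and $j$ is odd in $\mathsf r$. So we have an analytic solution of \eqref{euler} near the axis in $\R^3$.

2. Let $U_-$ be this solution evaluated at $(t,\mathsf r)=(\eps x,\eps r)$. Define $h_\eps(t)$ by
\[
2\int_0^{h_\eps(t)}(\rho u)(t,\eps r)\,r\,dr=1 .
\]
Then $r=h_\eps(\eps x)$ is a stream surface, $h_\eps=h+O(\eps^2)$ in $C^4$, and the mass flux is $\pi$. Since $u_0'>0$, the Mach number increases with $x$ and equals $1$ on a surface on which $\eps x=O(\eps^2)$.

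For every fixed $t_0\in(0,1)$, the conditions \eqref{hyph} and \eqref{hypU} hold on $t_0\le\eps x\le1$ after an affine change of $t$, with $K$ independent of $\eps$. Take $t_0$ so small that $p_e<P(t_0)$. For small $\eps$, Theorem \ref{mainthm} gives exactly one solution with $\Gam\subset\{\eps x\ge t_0\}$.

3. It remains to exclude a shock that has a point with $\eps x<t_0$. In this step the constants do not depend on $t_0$. The upstream normal Mach number exceeds $1$, so $|\kappa|\le C$ and $\Gam\subset\{\eps x<2t_0\}$. By \eqref{polar}, $0\le S-S_{in}\le Ct_0$. If $t_0$ is small, \eqref{pprime} holds for $x_1=1/\eps-\eps^{-1/2}$ and $p'=P(0)-c$, and $(P(0),S)$ stays in a compact set as in Lemma \ref{lempoint}. These are the only facts about the shock used in Lemma \ref{lemsection} and in the derivation of \eqref{exitest}. Taking $\hat p=P(0)$ there, we get
\[
(p_e-P(0))^2\le C(\eps^{1/6}+t_0).
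\]
Since $p_e<P(0)$, this is impossible when first $t_0$ and then $\eps$ are chosen small.
\end{proof}

\end{document}
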